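\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\sD}{\mathscr D}
\newcommand{\sG}{\mathscr G}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[The threshold in Fre\u\i man's theorem]{On Waring's problem: the sharp threshold\\ in Fre\u\i man's theorem for large exponents}
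\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55}
\keywords{Waring's problem, Fre\u\i man's theorem, smooth Weyl sums.}

\begin{abstract}
Let $k_1\le k_2\le\dots\le k_s$ be natural numbers, with $k_1$ exceeding an absolute constant. We prove that every large integer has the form $x_1^{k_1}+\dots+x_s^{k_s}$, with $x_i\in\N$, as soon as
\[
\sum_{i=1}^s k_i^{-1}\ge 4.
\]
The number $4$ is best possible, and the result confirms a prediction of Br\"udern and Wooley for large exponents. When the sum of reciprocals is at least $3.9$, we show that the only obstruction is a congruence modulo a power of $2$.
\end{abstract}
\maketitle

\section{Introduction}
Given natural numbers $2\le k_1\le k_2\le\dots\le k_s$, we ask whether the equation
\begin{equation}\label{1.1}
x_1^{k_1}+x_2^{k_2}+\dots+x_s^{k_s}=n
\end{equation}
has a solution in natural numbers for every large $n$. The relevant parameter is
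\[
\theta=\frac1{k_1}+\frac1{k_2}+\dots+\frac1{k_s}.
\]
According to a theorem of Fre\u\i man \cite{Fre}, proved in full by Scourfield \cite{Sco}, every tail of an infinite non-decreasing sequence of exponents has an initial segment with this property precisely when the sum of the reciprocals diverges. Br\"udern and Wooley \cite[Theorem 1.1 and Corollary 1.2]{BW} showed that the condition $\theta\ge 2\log k_1+4.71$ suffices, and they predicted that $\theta>4$ should be enough. We prove this when the exponents are large.

\begin{theorem}\label{T1}
There is an absolute constant $k_0$ with the following property. If $k_1\ge k_0$ and $\theta\ge 4$, then \eqref{1.1} has a solution in natural numbers for all sufficiently large $n$. However large $k_0$ is taken, the number $4$ cannot be replaced by a smaller one.
\end{theorem}

The examples which show that $4$ is best possible are $2$-adic, and our analytic estimates reach further.

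\begin{theorem}\label{T2}
Suppose that $k_1\ge k_0$ and $\theta\ge 3.9$, and let $2^v$ be the largest power of $2$ dividing all of $k_1,\dots,k_s$. Then \eqref{1.1} is soluble for all large $n$ if and only if $s\ge 2^{v+2}$. In that case the number of solutions is $\gg n^{\theta-1}$.
\end{theorem}

Since $s\ge\theta k_1$, the condition $s\ge 2^{v+2}$ can fail only when $\theta<4$ and $k_1=2^v$. It does fail when $s=2^{v+2}-1$ and every exponent equals $2^v$, and then $\theta=4-2^{-v}$. Thus Theorem \ref{T2} contains both assertions of Theorem \ref{T1}.

The term $2\log k_1$ in the condition of Br\"udern and Wooley has recently been removed. Chow and Dietmann \cite{CD} proved that $G(k)\ll k$ in Waring's problem, and by developing their method Davidson \cite[Theorem 12.1]{Dav1} showed that $\theta\ge 6.873$ suffices in \eqref{1.1}. For large $k_1$ this threshold is lowered to about $6.22$ in \cite{Dav2}, where number fields are also treated. Linear bounds in Waring's problem are also the subject of a preprint of Wooley \cite{Woo26}, which we have not seen. Our argument involves a passage to the limit and supplies no numerical value for $k_0$. The prediction of Br\"udern and Wooley therefore remains open for small $k_1$, where we do not improve on \cite{Dav1}. Nor do we reach the threshold $2$ that square-root cancellation suggests when there is no local obstruction.

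Next consider exponents in arithmetic progression. Let $R(k,r)$ be the least $s$ for which \eqref{1.1}, with $k_i=k+r(i-1)$, is soluble for all large $n$. When $r\ge1$ one has $\theta>r^{-1}\log(1+rs/k)$, and Theorem \ref{T2} has the following consequence.

\begin{corollary}\label{C3}
When $k\ge k_0$ and $r\ge 1$, one has $R(k,r)\le\lceil(e^{3.9r}-1)k/r\rceil$. In particular, $R(k,1)\le 49k$.
\end{corollary}

The bound $R(k,1)\le 100(k+1)^2$ was obtained in \cite{BW}, and the order of magnitude $k$ in \cite{Dav1}. With equal exponents, Theorem \ref{T2} gives $G(k)\le\lceil 3.9k\rceil$ for all large $k$ other than powers of $2$.

These results rest on a mean value estimate. Let $\mathscr A(P,R)$ be the set of natural numbers up to $P$ with no prime factor larger than $R$, and put
\[
f(\alpha;P,R)=\sum_{x\in\mathscr A(P,R)}e(\alpha x^k).
\]

\begin{theorem}\label{T4}
Suppose that $k\ge k_0$ and $t\ge 3.9k$, and that $\eta>0$ is small in terms of $k$ and $t$. Then
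\[
\int_0^1|f(\alpha;P,P^\eta)|^t\dd\alpha\ll P^{t-k}.
\]
\end{theorem}

Our point of departure is the idea of Chow and Dietmann to count large values on the fibres of the map $\alpha\mapsto m^k\alpha$. If a moment is too large, then a set on which $|f|\ge P^{1-\sigma}$ has large fibres. Their Gram matrix argument, of Hal\'asz--Montgomery type, gives a contradiction when the size of a fibre and the saving in certain exponential sums modulo $m^k$ \emph{each} exceed $P^{2\sigma}$. We require, in effect, only that the \emph{product} of these two quantities exceed $P^{2\sigma}$, for a range of sizes of $m$. The additional information comes from phases. A smooth Weyl sum is a sum of parts, each supported on the multiples of some $m$. It therefore correlates with one of these parts, and that part is constant on the corresponding fibres. By using three moduli together, we convert this correlation into a large trilinear form, which we then show cannot exist.

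After some preparation in \S2, we estimate exponential sums modulo $m^k$ in \S3. The trilinear form is bounded in \S4, the correlation is found in \S5, and the two are combined in \S6. In \S7 we deduce admissible exponents, and in \S8 we apply the Hardy--Littlewood method.

We write $e(z)=e^{2\pi iz}$ and $\T=\mathbb R/\Z$, and $p$ always denotes a prime. For real $\beta$, the distance to the nearest integer is $\|\beta\|$. The cardinality of a finite set $A$ is $|A|$, the average over $A$ is $\E_{a\in A}$, and Lebesgue measure is written $\mes$.

\section{Preliminary remarks on mean values}
In \S\S2--7 the integer $k$ is large and $s$ is a non-negative real number. Except in \S\S4--6, implicit constants in Vinogradov's notation may depend on $k$, $s$, $\eps$ and $\eta$, and a statement involving $\eps$ is asserted for each $\eps>0$, provided that $R\le P^\eta$ with $\eta$ sufficiently small. A number $\Delta_s$ is an \emph{admissible exponent} if $\int_0^1|f(\alpha;P,R)|^s\dd\alpha\ll P^{s-k+\Delta_s+\eps}$.

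We need a class of sums that is closed under the removal of terms. Let $\sD$ be the set of natural numbers whose prime factors all lie in $(k,R]$, and let $\sG(Y)$ consist of the sums
\[
g(\alpha)=Y^{-1}\sum_{x\in\sD,\ x\le Y}c_xe(\alpha x^k)\qquad(|c_x|\le1).
\]
We say that $g$ is \emph{coprime to} $r$ if $c_x=0$ whenever $(x,r)>1$. A subsum $g^*$ of $g$ in which only multiples of $d$ occur has the form
\begin{equation}\label{2.1}
g^*(\alpha)=d^{-1}h(d^k\alpha),\qquad h\in\sG(Y/d).
\end{equation}
We produce such subsums by the factorisation of Vaughan \cite[Lemma 10.1]{Vau}. When $y\in\sD$ and $y>M\ge1$, list the prime factors of $y$, with multiplicity, in decreasing order, and let $\pi_M(y)$ be the shortest initial product exceeding $M$. Then $M<\pi_M(y)\le MR$, and $\pi_M(\pi_{M'}(y))=\pi_M(y)$ for $M\le M'<y$.

Let $\Delta_k(s)$ be the infimum of those $\Delta\ge0$ for which there is an $\eta>0$ such that $\int_0^1|g|^s\dd\alpha\ll P^{\Delta-k}$, uniformly for $P\ge1$, $R\le P^\eta$ and $g\in\sG(P)$. This function of $s$ is non-increasing, it is convex by H\"older's inequality, and $\Delta_k(0)=k$. On treating $Y\le P^{\eps/k}$ trivially, we see that
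\begin{equation}\label{2.2}
\int_0^1|g|^s\dd\alpha\ll P^\eps Y^{\Delta_k(s)-k}\qquad(1\le Y\le P,\ g\in\sG(Y)).
\end{equation}

\begin{lemma}\label{L2}
When $s\ge k$, the exponent $\Delta_k(s)$ is admissible.
\end{lemma}

\begin{proof}
One has $f(\alpha;P,R)=\sum_z(P/z)g_z(z^k\alpha)$ with $g_z\in\sG(P/z)$, where $z$ runs over the $\ll P^\eps$ elements of $\mathscr A(P,k)$. Now apply Minkowski's inequality and \eqref{2.2}.
\end{proof}

When $M\in\N$ and $S\subseteq\T$, we write $MS=\{M\alpha:\alpha\in S\}$. Taking preimages under multiplication by $M$ preserves measure, and
\begin{equation}\label{2.3}
M\mes S=\int_{MS}|\{\alpha\in S:M\alpha=\beta\}|\dd\beta .
\end{equation}
In particular, $\mes(MS)\ge\mes S$. Whenever we make a choice depending on a point of $\T$, there are finitely many options and we take the first suitable one, so that all sets remain measurable.

\section{An estimate of Weyl-type for power moduli}
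Put
\[
\rho_0=\frac12,\quad \rho_1=\frac14,\quad\rho_2=\frac7{75},\quad\rho_3=\frac7{120},\quad\rho_r=\frac1{(r+1)^2+1}\quad(r\ge4),
\]
and $j_r=r+1-r(r+1)\rho_r$. Thus $j_0=1$, and $r\le j_r\le r+\frac12$ for $r\ge1$. Let $\rho$ be the function on $[1,\infty)$ obtained by joining the points $(j_r,\rho_r)$ by line segments. It is decreasing, and $\rho(j)\ge1/(4j^2)$. We estimate the sum
\[
K_m(\gamma)=P^{-1}\sum_{x\le P,\ (x,m)=1}e(\gamma x^k).
\]
The argument is an arithmetic form of Heath-Brown's derivative estimate \cite{HB}, with an additional average over the length of the step in the manner of Vinogradov. For other estimates of this sum, see \cite[\S3]{CD} and \cite[\S3]{Dav1}.

\begin{lemma}\label{L3}
There is an absolute constant $C$ with the following property. Suppose that $j\ge1$, $Cj^2\le k$, $m\in\sD$ and $m^k\le P^j$. If $m^k\gamma\in\Z$ and $m^2\gamma\notin\Z$, then
\[
K_m(\gamma)\ll_k P^{-\rho(j)(1-Cj^2/k)}.
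\]
\end{lemma}

\begin{proof}
Let $q=P^{j'}$ be the denominator of $\gamma$, and let $r\ge1$ be least with $j'\le j_r$. Interpret $\rho(j')$ as $\frac12$ if $j'<1$. We shall show that
\begin{equation}\label{3.1}
K_m(\gamma)\ll P^{\eps-\rho(j')}m^{O(1/r)},
\end{equation}
with an absolute constant in the exponent. This suffices, because $j'\le j$, $r\le2j$, $m\le P^{j/k}$ and $\rho(j')\ge1/(4r^2)$.

Put $\delta=j'/(r+1)$ and $D=m\prod_{p^e\|q}p^{\lfloor e/(r+1)\rfloor}$. Then $D$ and $m$ have the same prime factors, $q\mid D^{r+1}$, and $P^\delta\le D\le mP^\delta$. The denominator $D_1$ of $\gamma D^r$ divides $D$, and $D_1\ge P^\delta m^{-r}$. We shall choose $\tau\ge0$ in such a way that $h=1-\delta-\tau$ is at least $1/(4r)$, and we put
\[
W=P/D,\qquad T=\lceil P^\tau\rceil,\qquad H=\lfloor W/T\rfloor .
\]
Since $C$ is large, we have $H\ge1$ and $H\gg P^h/m$ for large $P$.

Replace $x$ by $x+Dtz$, and average over $1\le z\le H$ and over those $t\le T$ coprime to $m$, of which there are at least $T/m$. Write $x=\xi+Dw$, with $1\le\xi\le D$, $(\xi,D)=1$ and $|w|\le2W$. The powers of $z$ beyond the $r$-th have integral coefficients. Hence
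\[
K_m(\gamma)\ll\E_{\xi,w,t}M(\mathbf v),\qquad M(\mathbf v)=H^{-1}\max_I\Bigl|\sum_{z\in I}e(v_1z+\dots+v_rz^r)\Bigr|,
\]
where $I$ runs over subintervals of $[1,H]$ and $v_i=\binom ki\gamma(Dt)^i(\xi+Dw)^{k-i}$. Put $\Lambda=\binom kr\gamma D^r\xi^{k-r}t^{r-1}$. Then $v_r\equiv t\Lambda\pmod1$, and when $r\ge2$ the value of $v_{r-1}$ is congruent to its value at $w=0$ plus $rw\Lambda$. The prime factors of $m$ exceed $k$. Hence $\Lambda$ has exact denominator $D_1$, and for fixed $t$ it takes each value modulo $1$ for a proportion $\ll P^\eps/D_1$ of the $\xi$.

When $r=1$ we take $\tau=0$. The hypothesis $q\nmid m^2$ means that $D_1>1$. So $M(\mathbf v)\ll(H\|\Lambda\|)^{-1}$ has mean $\ll P^\eps/H$, which gives \eqref{3.1}. When $r=2$ we again take $\tau=0$. Weyl differencing gives
\[
M(\mathbf v)^2\ll H^{-2}\sum_{|y|<H}\min(H,\|2y\Lambda\|^{-1}),
\]
and the right hand side has mean $\ll P^\eps(H^{-1}+D_1^{-1})$. Since $\delta\ge\frac12$ and $\rho(j')=(3-j')/6$ in this range, \eqref{3.1} follows.

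Suppose now that $r\ge3$. Divide $\T^r$ into boxes $\mathcal B$ with sides $H^{-1},\dots,H^{-r}$, and let $M(\mathcal B)$ be the supremum of $M$ on $\mathcal B$. By partial summation, $M(\mathcal B)\ll M(\mathbf v)$ for every $\mathbf v\in\mathcal B$. On removing the maximum over $I$ by completion, we therefore infer from Vinogradov's mean value theorem \cite{BDG,Woo19}, at the critical exponent, that
\[
\sum_{\mathcal B}M(\mathcal B)^{r(r+1)}\ll H^{r(r+1)/2}\int_{\T^r}M(\mathbf v)^{r(r+1)}\dd\mathbf v\ll P^\eps .
\]
H\"older's inequality now shows that $|K_m(\gamma)|^{r(r+1)}\ll P^\eps\varpi$, where $\varpi$ is the probability that two independent triples $(\xi,w,t)$ and $(\xi',w',t')$ give points in the same box.

For fixed $\xi,\xi',t,t'$, take differences of the pairs $(w,w')$ that contribute to $\varpi$. In this way we see that $\varpi\ll m^2(WT)^{-2}\sum\varpi(w,w',t,t')$. Here the sum is over $|w|,|w'|\le4W$ and over $t,t'$, and the summand is the probability that
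\[
\|t\Lambda-t'\Lambda'\|\le H^{-r}\quad\text{and}\quad\|r(w\Lambda-w'\Lambda')\|\le2H^{1-r}.
\]
At the cost of a factor $P^\eps$, we may treat $\Lambda$ and $\Lambda'$ as uniformly distributed on $D_1^{-1}\Z/\Z$. Put $y=wt'-w't$. Then $t\Lambda-t'\Lambda'$ is uniformly distributed, and when it is fixed, $r(w\Lambda-w'\Lambda')$ is uniformly distributed on a coset of the subgroup of order $D_1/(y,D_1)$. Thus
\[
\varpi(w,w',t,t')\ll P^\eps\bigl(H^{-r}+D_1^{-1}\bigr)\bigl(H^{1-r}+(y,D_1)/D_1\bigr).
\]
One has $|y|\le8WT$, and by the divisor bound each $y$ arises $\ll P^\eps WT$ times. Consequently
\[
\varpi\ll P^\eps m^2\bigl(H^{-r}+D_1^{-1}\bigr)\bigl((WT)^{-1}+H^{1-r}+D_1^{-1}\bigr)\ll P^{\eps-\Xi}m^{O(r)},
\]
where
\[
\Xi=\min(rh,\delta)+\min(h+2\tau,(r-1)h,\delta).
\]

It remains to choose $\tau$ so that $\Xi\ge r(r+1)\rho(j')$. As $\Xi$ is concave in $(j',\tau)$, we need do this only at the ends of $[j_{r-1},j_r]$, and may then interpolate linearly. At $j'=j_r$ take $\tau=0$. Then $rh\le\delta$, and $\Xi=(r+1)h=r(r+1)\rho_r$. At $j'=j_{r-1}$ take $\tau=r(r+1)\rho_{r-1}-1$. The triple $(\delta,h,\tau)$ is $(0.61,0.27,0.12)$ for $r=3$, and $(\frac{33}{50},\frac{13}{75},\frac16)$ for $r=4$. For $r\ge5$ one has
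\[
\delta=rh,\qquad h=\frac{r^2-r+2}{(r+1)(r^2+1)},\qquad\tau=\frac{r-1}{r^2+1}.
\]
In each case $rh\ge\delta$ and $h+2\tau\le\min((r-1)h,\delta)$. Hence $\Xi=\delta+h+2\tau=1+\tau$, as required.
\end{proof}

\section{A trilinear estimate}
This section and the next two are devoted to an estimate for large values. It involves the function
\[
\Omega(\lambda)=\min\Bigl\{1,\ \min_{j\ge1}\bigl(\lambda j+\rho(j)\bigr)\Bigr\}\qquad(\lambda>0).
\]
In these three sections $k$ runs through an increasing sequence. To each $k$ are attached numbers $P$ and $R\le P^{1/k^2}$, with $P$ so large that $\log P$ and the implicit constant in Lemma \ref{L3} are at most $P^{1/k^2}$, and $P\ge e^k$. All sums, sets and moduli may depend on $k$. The symbols $o$ and $O$ refer to the limit $k\to\infty$, and they are uniform in all points and indices under discussion. We write $X\lesssim Y$ when $X\le P^{o(1)}Y$.

Fix real numbers $\nu$, $\lambda$ and $\sigma$ with
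\[
\nu>0,\qquad\max(0,1-\nu/2)<\lambda\le1,\qquad0\le2\sigma<\Omega(\lambda),
\]
and put $s=\nu k$. We call a set $S\subseteq\T$ \emph{substantial} if $\mes S\ge P^{(\lambda-1)k+\sigma s-o(k)}$.

\begin{proposition}\label{P}
Suppose that
\begin{equation}\label{4.1}
\int_0^1|g|^s\dd\alpha\le P^{o(k)}Y^{(\lambda-1)k}\qquad(1\le Y\le P,\ g\in\sG(Y)).
\end{equation}
Then no $g\in\sG(P)$ satisfies $|g|\gtrsim P^{-\sigma}$ on a substantial set.
\end{proposition}

We assume \eqref{4.1} until the end of \S6. Fix $\kappa\in(0,\lambda)$ so close to $\lambda$ that $2\sigma<\Omega(\kappa)$ and
\[
\phi=(1-\kappa)/\nu<\tfrac12 .
\]
We may then fix numbers $1=J_1<J_2<\dots<J_l$ with
\begin{equation}\label{4.2}
2\sigma<\kappa J_i+\rho(J_{i+1})\quad(1\le i<l),\qquad2\sigma<\kappa J_l .
\end{equation}
A \emph{chain} is a tuple $\bfa=(a_1,\dots,a_l)$ of elements of $\sD$ with $a_1\mid a_2\mid\dots\mid a_l$ and $P^{J_i/k}<a_i\le P^{J_i/k}R$. We write $G_i(\bfa)=a_i^{-k}\Z/\Z$ and $G(\bfa)=G_l(\bfa)$. A subset of $\T$ is \emph{$\bfa$-regular} if, for each $i$, every coset of $G_i(\bfa)$ that meets it contains $\gtrsim P^{\kappa J_i}$ of its points. For subsets of $G(\bfa)$ we say simply \emph{regular}. A subset of a given set is \emph{dense} if its relative cardinality, or relative measure, is $\gtrsim1$.

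Three facts will be used repeatedly. First, a union of regular sets is regular. Second, a dense subset of a finite regular set contains a dense regular subset. To see this, discard for $i=1,\dots,l$ in turn the cosets of $G_i(\bfa)$ in which the remaining density is less than $1/(2l)$ times the original overall density. Third, a non-negative function that is $\lesssim1$, and has mean $\gtrsim1$, is $\gtrsim1$ on a dense set.

\begin{lemma}\label{L4}
Let $\bfa,\bfb,\bfc$ be chains, and let $A,B,C$ be non-empty regular subsets of $G(\bfa)$, $G(\bfb)$, $G(\bfc)$ respectively. Suppose that $g\in\sG(P)$ is coprime to $a_lb_lc_l$, and that $|g|\lesssim P^{-\sigma}$ on $\beta+A+B+C$. Then there are no functions $u,v,w$ of modulus $\lesssim1$ for which
\[
\Phi=\E_{a\in A,\,b\in B,\,c\in C}\,g(\beta+a+b+c)u(a,b)v(b,c)w(c,a)
\]
satisfies $|\Phi|\gtrsim P^{-\sigma}$.
\end{lemma}

\begin{proof}
A \emph{box of level $i$} is a product $A'\times B'\times C'$ of non-empty intersections of $A,B,C$ with cosets of $G_i(\bfa),G_i(\bfb),G_i(\bfc)$. We consider $\Phi$ on such boxes. We give their sides the uniform probability measure and regard $u,v,w$ as kernels of operators, with operator norm $\|\cdot\|_{\rm op}$ and Hilbert--Schmidt norm $\|\cdot\|_2$. Call a kernel \emph{tame} if each of its rows and columns has mean square $\lesssim1$.

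Let $X_x$ denote multiplication by the function $\gamma\mapsto e(\gamma x^k)$, on any side of the box. Then
\begin{equation}\label{4.3}
\Phi=P^{-1}\sum_{x\le P}c_xe(\beta x^k)\tr(X_xuX_xvX_xw).
\end{equation}
From this, and from the bound for $g$, we obtain the respective estimates
\begin{equation}\label{4.4}
|\Phi|\le\|u\|_{\rm op}\|v\|_2\|w\|_2,\qquad|\Phi|\lesssim P^{-\sigma}\bigl\||u|\bigr\|_{\rm op}\|v\|_2\|w\|_2 ,
\end{equation}
together with their cyclic permutations.

Suppose that $|\Phi|\gtrsim P^{-\sigma}$ for tame kernels on a box of level $i$. Split the singular value decomposition of each kernel into dyadic ranges. By \eqref{4.4}, singular values below $P^{-1}$ may be ignored. Each piece arises from the kernel by composing with an orthogonal projection, on whichever side we please. So it is tame, and its rank is no larger. We may therefore assume that the non-zero singular values of each kernel lie in one dyadic range. By symmetry we may also assume that $\zeta=\|u\|_{\rm op}$ is the largest of the three operator norms. We claim that then
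\begin{equation}\label{4.5}
P^{-\sigma}\lesssim|\Phi|\lesssim\zeta^{-1}P^{-\kappa J_i}+\zeta P^{-\rho(J_i)} .
\end{equation}

Let $\Pi$ and $\Pi'$ be the projections onto the ranges of $u$ and $u^*$. Since $\Pi\le4\zeta^{-2}uu^*$ and $\Pi'\le4\zeta^{-2}u^*u$, their ranks and all values of their kernels are $\lesssim\zeta^{-2}$. The trace in \eqref{4.3} has modulus at most $\zeta\|\Pi'X_xv\|_2\|wX_x\Pi\|_2$. Moreover,
\[
P^{-1}\sum_{x\le P,\ (x,b_i)=1}\|\Pi'X_xv\|_2^2=\E_{b,b'\in B'}\Pi'(b',b)\,(vv^*)(b,b')K_{b_i}(b-b').
\]
For each $b$ there are at most $b_i^2\lesssim1$ points $b'$ with $b_i^2(b-b')\in\Z$. The kernel $vv^*$ is $\lesssim1$, so these pairs contribute $\lesssim\zeta^{-2}/|B'|\lesssim\zeta^{-2}P^{-\kappa J_i}$. By Lemma \ref{L3} the remaining pairs contribute
\[
\lesssim P^{-\rho(J_i)}\|\Pi'\|_2\|vv^*\|_2\lesssim P^{-\rho(J_i)}\zeta^{-1}\|v\|_{\rm op}\le P^{-\rho(J_i)}.
\]
The same estimates apply to $\|wX_x\Pi\|_2^2$, and \eqref{4.5} follows by Cauchy's inequality.

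Assume that the lemma is false. We show by downward induction that, for each $i$, there are tame kernels on a box of level $i$ with $|\Phi|\gtrsim P^{-\sigma}$, one of which has rank $\lesssim P^{2\sigma-2\rho(J_i)}$. For $i=1$ this is absurd, since $\sigma<\frac12=\rho(1)$.

When $i=l$, the first bound in \eqref{4.4} gives $\zeta\gtrsim P^{-\sigma}$. By \eqref{4.2} the first term on the right of \eqref{4.5} is then negligible. Hence $\zeta\gtrsim P^{\rho(J_l)-\sigma}$, and $u$ has the required rank.

Now suppose the assertion known on a box of level $i+1$, and divide this into boxes of level $i$. This divides each row and each column of $u$ into segments. Call a segment heavy if the mean square of $u$ on it exceeds $P^{2\eps}$. The restriction of $|u|$ to the heavy row segments has row means $\lesssim P^{-\eps}$ and column means $\lesssim1$, so by Schur's test its operator norm is $\lesssim P^{-\eps/2}$. The same applies to columns, and to $v$ and $w$. Let $\eps$ tend to $0$ sufficiently slowly, and replace the kernels by $0$ on all heavy segments. By the second bound in \eqref{4.4} we still have $|\Phi|\gtrsim P^{-\sigma}$, and so the same is true on one of the smaller boxes. On that box the kernels are tame, and their ranks have not increased.

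Pass to dyadic pieces as above. By the second bound in \eqref{4.4} each piece has Hilbert--Schmidt norm $\gtrsim1$, and one has rank $\lesssim P^{2\sigma-2\rho(J_{i+1})}$. Therefore $\zeta\gtrsim P^{\rho(J_{i+1})-\sigma}$. By \eqref{4.2} the first term on the right of \eqref{4.5} is again negligible. Hence $\zeta\gtrsim P^{\rho(J_i)-\sigma}$, and the induction is complete.
\end{proof}

\section{A descent argument}
Let $r\in\sD$ satisfy $r^k\le P^{O(1)}$, and let $S$ be a substantial set. Suppose that a non-empty set $U_\alpha\subseteq r^{-k}\Z/\Z$ is given for each $\alpha\in S$. We put
\[
\langle h,h'\rangle_{\alpha,m}=\E_{\gamma\in U_\alpha}h(m^k(\alpha+\gamma))\overline{h'(m^k(\alpha+\gamma))},
\]
and write $\|h\|_{\alpha,m}$ for the associated seminorm. The next lemma supplies a chain along which the fibres are large, together with two correlated sums of which one is constant on those fibres.

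\begin{lemma}\label{L5}
Suppose that $g\in\sG(P)$ is coprime to $r$, and that $\|g\|_{\alpha,1}\gtrsim P^{-\sigma}$ for $\alpha\in S$. Then there exist a natural number $m$ coprime to $r$, a chain $\bfa$, sums $g',g''\in\sG(P)$ coprime to $r$, and a dense set $S'\subseteq S$, with the following properties.
\begin{enumerate}
\item[(i)] The sum $g'$ is coprime to $a_l$, and $g''$ is invariant under translation by $G(\bfa)$.
\item[(ii)] One has $|\langle g',g''\rangle_{\alpha,m}|\gtrsim P^{-2\sigma}$ for $\alpha\in S'$.
\item[(iii)] Every dense subset of $S'$ contains a dense subset $S''$ for which $m^kS''$ is $\bfa$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an extremal choice. Consider quintuples $(m,h,T,V,N)$ of the following kind. The number $m\in\sD$ and the sum $h\in\sG(P/m)$ are coprime to $r$. The set $T\subseteq S$ has positive measure, and $\|h\|_{\alpha,m}\ge V>0$ on $T$. Finally, multiplication by $m^k$ is at most $N$-to-one on $T$. Write $\delta=\mes T/\mes S$.

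The set $m^kT$ is covered by $r^k$ translates of the set where $|h|\ge V$. So \eqref{2.3} and \eqref{4.1} give $m^k\mes T/N\le P^{o(k)}V^{-s}(P/m)^{(\lambda-1)k}$. Since $S$ is substantial, it follows that
\begin{equation}\label{5.1}
\delta m^{\lambda k}V^s/N\le P^{-\sigma s+\psi},
\end{equation}
where $\psi=o(k)$ is independent of the quintuple. We may suppose that $\psi\ge1$, and that $\|g\|_{\alpha,1}^s\ge P^{-\sigma s-\psi}$ on $S$. Put $\omega=\sqrt{k\psi}$, and fix a quintuple for which
\[
\Psi=\delta^\omega m^{\kappa k}V^s/N
\]
is at least half its supremum. Comparison with the case $(m,h,T,N)=(1,g,S,1)$ shows that $\Psi\ge\frac12P^{-\sigma s-\psi}$. By \eqref{5.1}, therefore, $\delta^{1-\omega}m^{(\lambda-\kappa)k}\le2P^{2\psi}$. Thus $\delta\gtrsim1$ and $m\lesssim1$. As $V^s\ge\Psi m^{-\kappa k}$, we also have $V\gtrsim P^{-\sigma}$. From now on we omit the subscripts $\alpha,m$, and write $\mathbb P$ for relative measure in $T$.

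Let $h^*$ be a subsum of $h$ involving only multiples of $d$. Suppose that $\|h^*\|\ge LV/d$ on a set $T^*\subseteq T$ on which multiplication by $(md)^k$ is at most $N^*$-to-one. Then \eqref{2.1} yields a competing quintuple, whence
\begin{equation}\label{5.2}
\mathbb P(T^*)^\omega d^{\kappa k}L^s\le2N^*/N .
\end{equation}
One may always take $N^*=d^kN$. Since $\phi s=(1-\kappa)k$, it follows that for any $E>0$ one has
\begin{equation}\label{5.3}
\mathbb P\bigl(\|h^*\|\ge EVd^{\phi-1}\bigr)\le(2E^{-s})^{1/\omega}.
\end{equation}

Next we find the correlation. Expand $\langle h,h\rangle$ as a sum over pairs $(x,y)$, and let $\Gamma$ be the contribution of the coprime pairs. Then $\Gamma=\sum_{d\in\sD}\mu(d)\|h_d\|^2$, where $h_d$ is the subsum over all multiples of $d$. Fix $\phi'\in(\phi,\frac12)$. Every $d>1$ in $\sD$ exceeds $k$, and $s/\omega\to\infty$. So \eqref{5.3} shows that $\|h_d\|\le Vd^{\phi'-1}$ outside a set of relative measure $d^{-2}$. Consequently $\Gamma\ge\frac12V^2$ on at least half of $T$.

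Write $M_i=P^{J_i/k}$. The terms of $\Gamma$ with $y\le M_l$ contribute at most $mM_l/P\le\frac14V^2$, and we discard them. We sort the others according to $\pi_{M_1}(y)$, then according to $\pi_{M_2}(y)$, and so on. The reciprocals of the multiples of $a$ up to $P$ have sum at most $(1+\log P)/a$. Hence, for each $\alpha$ with $\Gamma\ge\frac12V^2$, there is a chain $\bfa$ such that, for every $i$, the terms with $\pi_{M_i}(y)=a_i$ have a sum of modulus at least $V^2a_i^{-1}P^{-o(1/k)}$. In these terms $(x,a_i)=1$. We retain this condition and remove the condition $(x,y)=1$ by M\"obius inversion. This yields $d_i$, coprime to $a_i$, with
\begin{equation}\label{5.4}
|\langle h_i',h_i''\rangle|\ge V^2(a_id_i)^{-1}P^{-o(1/k)}.
\end{equation}
Here $h_i'$ is the subsum of $h$ over $x$ with $d_i\mid x$ and $(x,a_i)=1$, and $h_i''$ is the subsum over $y>M_l$ with $d_i\mid y$ and $\pi_{M_i}(y)=a_i$. Only multiples of $a_id_i$ occur in $h_i''$.

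Put $Z=\prod_ia_id_i$, and note that $Z>k$. The sum of $Z^{-2}$ over all possible choices is $O(1)$. So a single choice of the $a_i$ and $d_i$ serves on a set of relative measure at least $2Z^{-3}$. Apply \eqref{5.3} with $E=(2Z^{4\omega})^{1/s}=Z^{o(1)}$. We obtain a set $T_1$ with $\mathbb P(T_1)\ge Z^{-3}$ on which \eqref{5.4} holds and
\[
\|h_i'\|\le EVd_i^{\phi-1},\qquad\|h_i''\|\le EV(a_id_i)^{\phi-1}\qquad(1\le i\le l).
\]
These bounds and \eqref{5.4} give $d_i^{1-2\phi}\le E^2a_i^\phi P^{o(1/k)}$. On taking the product over $i$, we find that $Z=P^{O(1/k)}$, and thus $E=P^{o(1/k)}$. In particular, the sums $g'=h_l'/m$ and $g''=h_l''/m$ lie in $\sG(P)$ and satisfy (i), and (ii) holds on $T_1$.

It remains to examine the fibres. By \eqref{5.4} and the bound for $\|h_i'\|$, on $T_1$ we have $\|h_i''\|\ge L_iV/(a_id_i)$, where $L_i=d_i^{1-\phi}P^{-o(1/k)}$. Since $1-\phi>\phi$, it follows that $L_i^s\gtrsim d_i^{(1-\kappa)k}$. Also $Z^{4\omega}\lesssim1$. Hence \eqref{5.2} provides a number
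\[
N_i\gtrsim N(a_id_i)^{\kappa k}d_i^{(1-\kappa)k}\ge NP^{\kappa J_i}d_i^k
\]
with the following property. For multiplication by $(ma_id_i)^k$ on $T_1$, the union of the fibres with at most $N_i$ points has $\mathbb P$-measure less than $Z^{-4}$. Remove these $l$ unions from $T_1$, and call the remaining dense set $S'$. By \eqref{2.3},
\begin{equation}\label{5.5}
\mes\bigl((ma_i)^kS'\bigr)\le\mes\bigl((ma_id_i)^kS'\bigr)\lesssim\frac{(ma_i)^k\mes S}{NP^{\kappa J_i}} .
\end{equation}

Take a dense subset of $S'$. For $i=1,\dots,l$ in turn, discard those fibres of multiplication by $(ma_i)^k$ in which fewer than $NP^{\kappa J_i-\eps}$ points remain. By \eqref{2.3} and \eqref{5.5} the measure discarded is $\lesssim P^{-\eps}\mes S$. If $\eps\to0$ sufficiently slowly, a dense set $S''$ is left. The later steps remove only whole fibres of the earlier maps, and multiplication by $m^k$ is at most $N$-to-one on $S''$. So $m^kS''$ is $\bfa$-regular, and (iii) is proved.
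\end{proof}

\section{The large values of smooth Weyl sums}
We now prove Proposition \ref{P}, assuming to the contrary that some $g\in\sG(P)$ satisfies $|g|\gtrsim P^{-\sigma}$ on a substantial set. Lemma \ref{L5} will be applied three times, once for each side of a box forbidden by Lemma \ref{L4}. The first two sides are made as large as possible, so that they are essentially unchanged as we move along the third.

Say that $F(\beta)\lesssim P^\ell$ holds \emph{typically} if, for each fixed $\eps>0$, the set where $F(\beta)>P^{\ell+\eps}$ is not substantial along any subsequence. For large $k$ that set is then smaller than any given substantial set by a factor $P^{ck}$, with $c=c(\eps)>0$. Let $\eps\to0$ slowly. Given a substantial set, a number $m$, and a collection of $P^{O(1)}$ points $\gamma$, we can therefore discard at most half of the set so that $F(m^k\alpha+\gamma)\lesssim P^\ell$ for all remaining $\alpha$ and all $\gamma$. By \eqref{4.1}, every $h\in\sG(P)$ typically satisfies $|h|\lesssim P^{-\sigma}$. Whenever we apply Lemma \ref{L5}, we may accordingly suppose that
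\begin{equation}\label{6.1}
|g'|\lesssim P^{-\sigma}\quad\text{and}\quad|g''|\lesssim P^{-\sigma}\qquad\text{on }m^kS'+r^{-k}\Z .
\end{equation}

\subsection*{The first side}
A \emph{line system of size $\ell$} consists of a chain $\bfb$, a sum $g\in\sG(P)$ coprime to $b_l$, and a substantial $\bfb$-regular set $S$ on which $|g|\gtrsim P^{-\sigma}$, such that every coset of $G(\bfb)$ meeting $S$ contains $\gtrsim P^\ell$ of its points. It need only be defined along a subsequence.

Line systems exist. Indeed, apply Lemma \ref{L5} with $r=1$ and $U_\alpha=\{0\}$. By (ii) and \eqref{6.1}, one has $|g'|\gtrsim P^{-\sigma}$ on the regular set supplied by (iii). The sizes of line systems are at most $J_l$, and we let $\ell_1$ be their supremum. It is attained: take systems whose sizes tend to $\ell_1$, and select from the $n$-th of them one large value of $k$ at which all of its $o(1)$ terms are smaller than $1/n$. We pass to the resulting subsequence. The maximality of $\ell_1$ has the following consequence.

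\medskip\noindent
(A) \emph{Let $h\in\sG(P)$ be coprime to $b_l$. For $\beta$ in some subset of $\T$, let $B_\beta\subseteq G(\bfb)$ be regular, with $|h|\gtrsim P^{-\sigma}$ on $\beta+B_\beta$. Then typically $|B_\beta|\lesssim P^{\ell_1}$.}

\medskip\noindent
For otherwise the union of the sets $\beta+B_\beta$ with $|B_\beta|>P^{\ell_1+\eps}$ would give a line system of size $\ell_1+\eps$.

\subsection*{The second side}
A \emph{rectangle system of size $\ell$} consists of chains $\bfb$ and $\bfc$, a sum $g\in\sG(P)$ coprime to $b_lc_l$, a substantial set $S$, and regular sets $B_\alpha\subseteq G(\bfb)$ and $C_\alpha\subseteq G(\bfc)$ for $\alpha\in S$, such that
\[
|B_\alpha|\gtrsim P^{\ell_1},\qquad|C_\alpha|\gtrsim P^\ell,\qquad\E_{b\in B_\alpha}|g(\alpha+b+c)|^2\gtrsim P^{-2\sigma}\quad(c\in C_\alpha).
\]
To construct one, apply Lemma \ref{L5} to a line system of size $\ell_1$, with $r=b_l$ and $U_\alpha=(S-\alpha)\cap G(\bfb)$. Call the new chain $\bfc$, and let $S_1=m^kS''$ be the substantial $\bfc$-regular set given by (iii). Multiplication by $m^k$ is an automorphism of each $G_i(\bfb)$. So by (ii) and \eqref{6.1}, for each $\beta\in S_1$ there is a regular set $B'_\beta\subseteq G(\bfb)$ with $|B'_\beta|\gtrsim P^{\ell_1}$, such that both $|g'|$ and $|g''|$ are $\gtrsim P^{-\sigma}$ on $\beta+B'_\beta$. Put
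\[
C_\beta=(S_1-\beta)\cap G(\bfc),\qquad B_\beta=\bigcup_{c\in C_\beta}B'_{\beta+c}.
\]
Since $g''$ is invariant under $G(\bfc)$, one has $|g''|\gtrsim P^{-\sigma}$ on $\beta+B_\beta$. By (A), we have $|B_\beta|\lesssim P^{\ell_1}$ on a substantial set of $\beta$. For these $\beta$ each set $B'_{\beta+c}$ is dense in $B_\beta$, and so we have a rectangle system for $g'$.

As before, there is a rectangle system of largest size $\ell_2$, and we pass to the corresponding subsequence. We then have the following.

\medskip\noindent
(B) \emph{In any rectangle system, typically $|C_\alpha|\lesssim P^{\ell_2}$.}

\subsection*{The third side}
Take a rectangle system of size $\ell_2$. By restricting $S$ to a suitable half-open interval of length $c_l^{-k}$, we may suppose that the points $\alpha+c$, with $\alpha\in S$ and $c\in C_\alpha$, are distinct. Apply Lemma \ref{L5} to the set of these points, with $r=b_lc_l$ and $U_{\alpha+c}=B_\alpha$. We obtain new objects $m$, $\bfa$, $g'$, $g''$ and $S'$. Put
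\[
F(\gamma)=P^{2\sigma}g'(m^k\gamma)\overline{g''(m^k\gamma)},\qquad\widetilde C_\alpha=\{c\in C_\alpha:\alpha+c\in S'\}.
\]
At least half of $S'$ comes from points $\alpha$ for which $\widetilde C_\alpha$ is dense in $C_\alpha$. Fix such an $\alpha$. By \eqref{6.1} one has $|F|\lesssim1$ on $\alpha+B_\alpha+\widetilde C_\alpha$. By (ii), there are unimodular numbers $z_c$ for which the function
\[
\chi(b)=\bigl|\E_{c\in\widetilde C_\alpha}z_cF(\alpha+b+c)\bigr|
\]
has mean $\gtrsim1$ on $B_\alpha$. It follows that
\[
\E_{c^\dagger\in\widetilde C_\alpha}\E_{b\in B_\alpha}\chi(b)|F(\alpha+b+c^\dagger)|\ge\E_{b\in B_\alpha}\chi(b)^2\gtrsim1 .
\]
Thus, for each $c^\dagger$ in a dense subset of $\widetilde C_\alpha$, there is a dense regular set $B'\subseteq B_\alpha$ on which $\chi(b)\gtrsim1$ and $|F(\alpha+b+c^\dagger)|\gtrsim1$. The first of these bounds shows that, for suitable unimodular numbers $u(b)$, one has
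\[
\E_{c\in\widetilde C_\alpha}\bigl|\E_{b\in B'}u(b)F(\alpha+b+c)\bigr|\gtrsim1 .
\]
The inner mean therefore has modulus $\gtrsim1$ for all $c$ in a dense regular subset $C'$ of $C_\alpha$, contained in $\widetilde C_\alpha$.

The points $\alpha+c^\dagger$ so obtained form a dense subset of $S'$. By (iii), their images $\beta=m^k(\alpha+c^\dagger)$ include a substantial $\bfa$-regular set $S_2$. For each $\beta\in S_2$ choose one such representation, and put $B'_\beta=m^kB'$ and $C'_\beta=m^k(C'-c^\dagger)$. These sets are regular, with $|B'_\beta|\gtrsim P^{\ell_1}$ and $|C'_\beta|\gtrsim P^{\ell_2}$. Moreover $|g''|\gtrsim P^{-\sigma}$ on $\beta+B'_\beta$, and there is a unimodular function $u_\beta$ with
\begin{equation}\label{6.2}
\bigl|\E_{b\in B'_\beta}u_\beta(b)g'(\beta+b+c)\overline{g''(\beta+b+c)}\bigr|\gtrsim P^{-2\sigma}\qquad(c\in C'_\beta).
\end{equation}
For $\beta\in S_2$, define the regular sets
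\[
A_\beta=(S_2-\beta)\cap G(\bfa),\qquad B^*_\beta=\bigcup_{a\in A_\beta}B'_{\beta+a},\qquad C^*_\beta=\bigcup_{a\in A_\beta}C'_{\beta+a}.
\]

Recall that $g''$ is invariant under $G(\bfa)$. Thus $|g''|\gtrsim P^{-\sigma}$ on $\beta+B^*_\beta$, and (A) shows that $|B^*_\beta|\lesssim P^{\ell_1}$ on a substantial set of $\beta$. For these $\beta$ each $B'_{\beta+a}$ is dense in $B^*_\beta$. We apply \eqref{6.1} and \eqref{6.2} at the points $\beta+a$, and use the invariance again, to obtain
\[
\E_{b\in B^*_\beta}|g''(\beta+b+c)|^2\gtrsim P^{-2\sigma}\qquad(c\in C^*_\beta).
\]
This is a rectangle system for $g''$. By (B), we may fix one of these points $\beta$ for which also $|C^*_\beta|\lesssim P^{\ell_2}$. Then each $C'_{\beta+a}$ is dense in $C^*_\beta$.

Finally, we define three functions on $A_\beta\times B^*_\beta\times C^*_\beta$. Let $u(a,b)=u_{\beta+a}(b)$ for $b\in B'_{\beta+a}$, and let $u(a,b)=0$ otherwise. Let $v(b,c)=P^\sigma\overline{g''(\beta+b+c)}$. For $c\in C'_{\beta+a}$, let $w(c,a)$ be the unimodular factor that makes the mean in \eqref{6.2}, formed at $\beta+a$, positive, and let $w(c,a)=0$ otherwise. Then
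\[
\E_{a,b,c}\,g'(\beta+a+b+c)u(a,b)v(b,c)w(c,a)\gtrsim P^{-\sigma}.
\]
The sum $g'$ is coprime to $a_lb_lc_l$, and \eqref{6.1} supplies the required upper bounds for $g'$ and $v$. This contradicts Lemma \ref{L4}, and Proposition \ref{P} is proved.

\section{Admissible exponents}
Proposition \ref{P} yields a differential inequality for the function
\[
\Theta(\nu)=\limsup_{k\to\infty}\Delta_k(\nu k)/k ,
\]
which is convex and non-increasing, with $\Theta(0)=1$.

\begin{lemma}\label{L71}
One has $\Theta(3.899)=0$.
\end{lemma}

\begin{proof}
Suppose that $\nu>0$, and that $\lambda=\Theta(\nu)$ exceeds $\max(0,1-\nu/2)$. We first show that the right derivative of $\Theta$ at $\nu$ is at most $-\frac12\Omega(\lambda)$. If not, there is a positive $\sigma_0<\frac12\Omega(\lambda)$ such that $\Theta(\nu+t)>\lambda-\sigma_0t>0$ for all small $t>0$. Let $t$ run through a sequence tending to $0$, and choose increasing integers $k\ge t^{-2}$ with
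\[
\Delta_k(\nu k)\le(\lambda+t^2)k,\qquad\Delta_k((\nu+t)k)>(\lambda-\sigma_0t)k .
\]
Take $R=P^\eta$, with $\eta\le k^{-2}$ small. By \eqref{2.2}, the hypothesis \eqref{4.1} holds for all large $P$, with the factor $P^{2t^2k}$. Moreover, there are arbitrarily large $P$ for which some $g\in\sG(P)$ has $\int_0^1|g|^{(\nu+t)k}\dd\alpha\ge P^{(\lambda-1-\sigma_0t)k}$. A dyadic dissection gives a number $\sigma_k\ge0$ and a set $S$, on which $|g|\ge P^{-\sigma_k}$, with
\[
\mes S\ge P^{(\lambda-1+(\nu+t)\sigma_k-\sigma_0t-t^2)k}.
\]
Comparison with \eqref{4.1} shows that $\sigma_k\le\sigma_0+3t$. Along a subsequence, $\sigma_k$ tends to a limit $\sigma\le\sigma_0$. Then $S$ is substantial, contrary to Proposition \ref{P}.

Put $I(\lambda)=\int_0^\lambda2\,\Omega(y)^{-1}\dd y$ and $\nu_1=I(1)$. We verify below that $\nu_1<3.899$. Suppose that $\Theta(\nu_1)>0$, and let $\nu_0$ be the largest $\nu\le\nu_1$ with $\Theta(\nu)\le1-\nu/2$. Then $\nu_0<2\le\nu_1$, and by what we have just proved, $I(\Theta(\nu))+\nu$ is non-increasing on $(\nu_0,\nu_1]$. Since $\Omega\le1$, we obtain
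\[
I(\Theta(\nu_1))+\nu_1\le I(1-\nu_0/2)+\nu_0\le I(1)=\nu_1 .
\]
This is a contradiction, and so $\Theta(\nu_1)=0$.

It remains to estimate $I(1)$. The numbers $\lambda_r=(\rho_{r-1}-\rho_r)/(j_r-j_{r-1})$ decrease. For $r\le5$ this is seen in the table below, and from then on the numerators decrease while the denominators increase. Hence $\Omega(\lambda)=1$ for $\lambda\ge\frac12$, and $\Omega(\lambda)=\lambda j_r+\rho_r$ on $[\lambda_{r+1},\lambda_r]$. The latter interval contributes
\[
I_r=\frac2{j_r}\log\frac{\lambda_rj_r+\rho_r}{\lambda_{r+1}j_r+\rho_r}.
\]
\begin{center}
\begin{tabular}{lccccc}
\toprule
$r$&$1$&$2$&$3$&$4$&$5$\\
\midrule
$j_r$&$3/2$&$61/25$&$33/10$&$55/13$&$192/37$\\
$\lambda_r$&$1/2$&$1/6$&$7/172$&$31/1452$&$11/922$\\
upper bound for $I_r$&$0.9242$&$0.7819$&$0.2441$&$0.1751$&\\
\bottomrule
\end{tabular}
\end{center}
When $r\ge5$, put $y=\rho_r^{-1/2}$. Then $j_r\ge r+1/(r+1)\ge y-1$, and so
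\[
\lambda j_r+\rho_r\ge\lambda y+y^{-2}-\lambda\ge3(\lambda/2)^{2/3}-\lambda .
\]
With $z=(\lambda_5/2)^{1/3}$, it follows that $I(\lambda_5)\le6\log(3/(3-2z))<0.7733$. Altogether $I(1)<3.8986$.
\end{proof}

To pass from $\Delta_k(s)=o(k)$ to $\Delta_k(s)=o(1)$, we need an estimate for each individual $k$. The next lemma is the Gram matrix argument of Chow and Dietmann \cite[\S3]{CD}, in the form of a recursion for moments due to Davidson \cite[\S4]{Dav1}. We include a proof because our class of sums differs from theirs.

\begin{lemma}\label{L72}
Suppose that $k$ is large, $s\ge2k$, $k^{-6/5}\le\lambda\le\frac1{27}$ and $\Delta_k(s)\le\lambda k$. Then $\Delta_k(s+2)\le\lambda k-\frac13\lambda^{2/3}$.
\end{lemma}

\begin{proof}
Put $j=\frac13\lambda^{-1/3}$ and $\Delta'=\Delta_k(s+2)$, and fix a small $\delta>0$. Since $1\le j\le k^{2/5}$ and $\lambda j=1/(27j^2)$, the bound in Lemma \ref{L3} is $\ll P^{-3\lambda j}$. Let $g\in\sG(P)$. The points where $|g|^2\le P^{-\lambda j}$ contribute $\ll P^{\lambda(k-j)-k+\eps}$ to $\int_0^1|g|^{s+2}\dd\alpha$. We therefore consider the set $S$ where $V<|g|\le2V$, with $V^2\ge P^{-\lambda j}$.

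Let $S_0$ be the set on which, for some $d>P^\delta$, the subsum of $g$ over the multiples of $d$ has modulus at least $VP^{-\delta/4}$. By \eqref{2.1} and \eqref{2.2},
\begin{equation}\label{7.1}
V^{s+2}\mes S_0\ll P^{\Delta'-k+\eps}\sum_{d>P^\delta}d^{k-3(s+2)/4}\ll P^{\Delta'-k-\delta+\eps}.
\end{equation}

Let $m\in\sD$ satisfy $m^k\le P^j$. We claim that a coset of $m^{-k}\Z$ contains $\ll V^{-2}P^{k\delta+\eps}$ points of $S\setminus S_0$. At such a point, M\"obius inversion shows that the terms of $g$ with $(x,m)>P^\delta$ contribute $o(V)$. So for some $d\mid m$ with $d\le P^\delta$, the terms with $(x,m)=d$ have a sum of modulus $\gg VP^{-\eps}$. This sum is $h(d^k\alpha)$, where $h\in\sG(P)$ is coprime to $m'=m/d$. The points $d^k\alpha$ lie in one coset of $(m')^{-k}\Z$, and each has at most $d^k$ preimages. If $\alpha_1,\dots,\alpha_N$ are the distinct ones, then by Cauchy's inequality there are unimodular $z_n$ with
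\[
N^2V^2P^{-2\eps}\ll\sum_{n,n'}z_n\overline{z_{n'}}K_{m'}(\alpha_n-\alpha_{n'}).
\]
A reduced residue modulo $(m')^2$ has $\ll P^\eps$ roots of order $k$, and $(m')^2\le P$. By Parseval's identity, therefore, the pairs with $(m')^2(\alpha_n-\alpha_{n'})\in\Z$ contribute $\ll P^\eps N$. The other pairs contribute $\ll N^2P^{-3\lambda j}$, which is negligible. So $N\ll V^{-2}P^{3\eps}$, and the claim follows.

Now put $M=P^{j/k}/R$, and sort the terms of $g$ according to $m=\pi_M(x)$. This gives
\[
g(\alpha)=\sum_{m\in\sD,\ M<m\le MR}m^{-1}g_m(m^k\alpha)+O(M/P),\qquad g_m\in\sG(P/m).
\]
By H\"older's inequality, the claim, and \eqref{2.2}, we obtain
\begin{align*}
V^{s+2}\mes(S\setminus S_0)&\ll P^\eps V^2\max_m\int_{S\setminus S_0}|g_m(m^k\alpha)|^s\dd\alpha\\
&\ll P^{k\delta+\eps}\max_mm^{-k}(P/m)^{\lambda k-k}\ll P^{\lambda(k-j)-k+k\delta+\eps}.
\end{align*}
Together with \eqref{7.1}, this shows that $\Delta'\le\max(\Delta'-\delta,\lambda(k-j)+k\delta)$. Since $\delta$ is arbitrarily small, the lemma follows.
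\end{proof}

\begin{lemma}\label{L73}
For all large $k$, one has $\Delta_k(3.8995k)\le k^{-1/5}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L71}, we have $\Delta_k(3.899k)\le\lambda k$ with $\lambda=o(1)$. Each application of Lemma \ref{L72} lowers $\lambda^{1/3}$ by at least $1/(9k)$. We therefore reach $\lambda\le k^{-6/5}$ after $o(k)$ applications.
\end{proof}

\section{The minor and major arc contributions}
Write $f(\alpha)=f(\alpha;P,P^\eta)$. Let $\mathfrak M(Q)$ be the set of $\alpha\in[0,1)$ for which $|q\alpha-a|\le QP^{-k}$ for some coprime $a$ and $q$ with $1\le q\le Q$, and let $\mathfrak m(Q)$ be its complement.

\begin{lemma}\label{L8}
Suppose that $k\ge k_0$ and $t\ge3.9k$. Then there is a $\delta>0$ such that, for all sufficiently small $\eta>0$, one has
\[
\int_{\mathfrak m(Q)}|f(\alpha)|^t\dd\alpha\ll P^{t-k}Q^{-\delta}\qquad(1\le Q\le P^{1/(2k)}).
\]
\end{lemma}

\begin{proof}
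Put $Q_0=P^{1/(2k)}$. We quote the following consequence of \cite[Theorem 5.3 and Lemma 7.1]{BW23}; see also \cite[Lemmata 3.1 and 3.4]{BW}. If $2\le t_0\le t$, and an admissible exponent satisfies $\Delta_{t_0}<(t-t_0)/(10k)$, then the asserted bound holds for $Q=Q_0$. By Lemmata \ref{L2} and \ref{L73}, this applies with $t_0=3.8995k$ when $k$ is large.

Next suppose that $1\le Q\le Q_0$. On $\mathfrak M(Q)\setminus\mathfrak M(Q/2)$ one has $f(\alpha)\ll PQ^{\eps-1/(2k)}$. This is deduced from \cite[Lemmata 7.2 and 8.5]{VW} in the proof of \cite[Lemma 3.2]{BW}. The congruence $x^k\equiv y^k\pmod q$ holds for a proportion at most $\prod_{p\mid q}k/p$ of the pairs of residues. So by orthogonality,
\[
\int_{\mathfrak M(Q)}|f(\alpha)|^2\dd\alpha\ll QP^{2-k}\sum_{q\le Q}\prod_{p\mid q}\frac kp\ll Q^{1+\eps}P^{2-k}.
\]
The integral of $|f|^t$ over $\mathfrak M(Q)\setminus\mathfrak M(Q/2)$ is therefore $\ll P^{t-k}Q^{-1/2}$, and a dyadic summation completes the proof.
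\end{proof}

Since $\mes\mathfrak M(1)\ll P^{-k}$, the case $Q=1$ gives Theorem \ref{T4}.

We turn to Theorem \ref{T2}, and resume the notation of \eqref{1.1}. Put $P_i=n^{1/k_i}$, let $f_i$ be the smooth Weyl sum of degree $k_i$ over $\mathscr A(P_i,P_i^\eta)$, and write $\mathscr F=f_1\cdots f_s$. With $Q=(\log n)^{1/15}$, let $\mathfrak K$ be the set of $\alpha\in[0,1)$ within $Q/n$ of a rational number of denominator at most $Q$. The complement $\mathfrak k$ of $\mathfrak K$ lies in $\mathfrak m(Q)$. We apply H\"older's inequality with the exponents $t_i=\theta k_i\ge3.9k_i$, and then Lemma \ref{L8}, to find that for some $\delta>0$ one has
\begin{equation}\label{8.1}
\int_{\mathfrak k}|\mathscr F(\alpha)|\dd\alpha\ll\prod_{i=1}^s\bigl(P_i^{t_i}n^{-1}Q^{-\delta}\bigr)^{1/t_i}=n^{\theta-1}Q^{-\delta}.
\end{equation}

The major arcs are treated in \cite[\S\S6 and 7]{BW} under the sole condition $\theta>2$. It is shown there that, for a positive number $c$ depending on $\eta$ and the exponents,
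\begin{equation}\label{8.2}
\int_{\mathfrak K}\mathscr F(\alpha)e(-n\alpha)\dd\alpha=(c\,\mathfrak S(n)+o(1))n^{\theta-1}.
\end{equation}
The singular series $\mathfrak S(n)$ is the product of the $p$-adic densities of \eqref{1.1}, and the same sections show that the product over odd $p$ is $\gg1$, uniformly in $n$.

Suppose that $s\ge2^{v+2}$, and choose an index $i$ with $2^v\|k_i$. We can solve \eqref{1.1} modulo $2^{v+2}$ with $x_i=1$ and every other variable equal to $0$ or $1$. Every integer congruent to $1$ modulo $2^{v+2}$ is a $k_i$-th power in $\Z_2$. So the other variables may be lifted freely, and the $2$-adic density is at least $2^{-(v+2)(s-1)}$. Hence $\mathfrak S(n)\gg1$, and by \eqref{8.1} and \eqref{8.2} the equation \eqref{1.1} has $\gg n^{\theta-1}$ solutions.

Suppose instead that $s<2^{v+2}$. Since $s\ge3.9k_1$, we have $k_1=2^v$, and so $v$ is large. Then $x^{k_i}\equiv1\pmod{2^{v+2}}$ for odd $x$, and $2^{v+3}\mid x^{k_i}$ for even $x$. If $2^{v+2}\mid n$ in \eqref{1.1}, then all the $x_i$ are even, whence $2^{v+3}\mid n$. Thus no $n$ with $2^{v+2}\|n$ is represented. This completes the proof of Theorem \ref{T2}, and with it that of Theorem \ref{T1}.

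\end{document}
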